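\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{theorem}[dfn]{Theorem}
\newtheorem{corollary}[dfn]{Corollary}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{proposition}[dfn]{Proposition}
\newtheorem{definition}[dfn]{Definition}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{question}[dfn]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator*{\LIM}{LIM}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On generalized quasihomomorphisms and Meyer sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geometric or algebraic quasihomomorphism from an arbitrary group to a discrete group is, up to a bounded perturbation and on a subgroup of finite index, a homomorphism modulo a finitely generated central subgroup. Fujiwara and Kapovich proved this for the much narrower class of Ulam quasihomomorphisms. The underlying fact is that small doubling produces approximate subgroups even in the absence of amenability. We prove this, with polynomial bounds, for graphs of maps between arbitrary groups. We also prove it for relatively dense sets, thereby extending Lagarias' theorem on quasicrystals from $\R^n$ to all second countable locally compact groups.
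\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and let $H$ be a countable discrete group. A map $f: G\to H$ is a {\em quasihomomorphism} in the sense of Ulam \cite{Ulam} if there is a finite set $S\subset H$ such that
$$
f(xy)\in f(x)f(y)S
$$
for all $x,y\in G$. For $H=\Z$ these are the quasimorphisms, which exist in abundance by the work of Brooks \cite{Brooks}. Fujiwara and Kapovich \cite{FK} showed that noncommutative targets bring almost nothing new: every quasihomomorphism is assembled from a homomorphism and a central extension. An analogue for real algebraic targets was recently found by Douba, Fournier-Facio, Hughes and Machado \cite{DFHM}.

One may suspect that this rigidity is an accident of the definition. Its proof depends on the error being placed at the end of the product, and Ulam's condition does not even survive a bounded perturbation of $f$. Two notions free of this defect were introduced in \cite[\S 9]{FK}. The map $f$ is a {\em geometric}, respectively an {\em algebraic}, quasihomomorphism if for some finite $S\subset H$ and all $x,y\in G$,
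$$
f(xy)\in f(x)\,S\,f(y)\,S, \qquad\hbox{respectively}\qquad f(xy)\in S\,f(x)\,S\,f(y)\,S .
$$
These classes were expected to contain noncommutative versions of Brooks quasimorphisms. Examples were proposed with values in free groups \cite[\S 9.2]{FK} and in nilpotent groups \cite{BV}. Neither construction works: see \S\ref{sec:brooks} for the first and the erratum in \cite{BV} for the second. The only structure theorem for arbitrary $G$ and $H$ that we know of is due to Moravec \cite{Moravec}. He treated the case of a single error term, $f(xy)\in f(x)Sf(y)$, and showed that such maps are constant perturbations of quasihomomorphisms.

In this paper we show that no exotic examples exist, wherever the errors are placed. We use the following terminology.

\begin{definition}
Maps $f,f':G\to H$ are {\em close} if there is a finite set $T\subset H$ with $f'(x)\in f(x)T$ for all $x$. They are {\em bi-close} if, instead, $f'(x)\in Tf(x)T$. A quasihomomorphism $\varphi: G\to H$ is {\em central} if its defects $\varphi(y)^{-1}\varphi(x)^{-1}\varphi(xy)$ are central in the subgroup generated by $\varphi(G)$.
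\end{definition}

Thus a central quasihomomorphism becomes a homomorphism after dividing by a finitely generated central subgroup. Our first result is:

\begin{theorem}\label{main}
Let $f:G\to H$ be an algebraic quasihomomorphism from an arbitrary group to a countable discrete group. Then the restriction of $f$ to some finite index subgroup $G_o<G$ is bi-close to a central quasihomomorphism $\varphi: G_o\to H$. If $f$ is geometric, then $\varphi$ can be chosen close to $f|G_o$.
\end{theorem}

The theorem is proved in section \ref{sec:algebraic}. It rests on a statement in which the error set $S$ does not appear at all.

\begin{definition}
A map $f:G\to H$ between groups has {\em doubling at most $K$} if for every $y\in G$ the set of increments
$$
I(y)=\{f(x)^{-1}f(xy): x\in G\}
$$
has at most $K$ elements.
\end{definition}

A geometric quasihomomorphism has doubling at most $|S|^2$. To explain the name, let $\La\subset G\times H$ be the graph of $f$. Then $I(y)$ is the fiber of $\La^{-1}\La$ over $y$, so $\La^{-1}\La$ is at most $K$ times larger than $\La$, fiber by fiber.

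\begin{theorem}\label{thm:doubling}
Let $G, H$ be arbitrary groups and let $f:G\to H$ have doubling at most $K$. Then:

1. There is a $25K^{25}$-approximate subgroup $\Si\subset G\times H$ such that the graph of $f$ is covered by $K$ right translates of $\Si$, and $\Si$ is covered by $5K^{12}$ right translates of the graph.

2. There are a subgroup $G_1<G$ of index at most $K$, a quasihomomorphism $\varphi:G_1\to H$ and a finite set $T'\subset H$ such that
$$
\varphi(g)f(x)\in f(gx)T' \quad\hbox{for all } g\in G_1,\ x\in G.
$$
\end{theorem}

Conversely, a map satisfying Part 2 has doubling at most $|G:G_1|\cdot|T'|^2$, so this describes all maps of finite doubling. For finite $G$, Part 1 is, up to the exponents, a case of Tao's theorem \cite{Tao} that sets of small doubling are controlled by approximate subgroups. That theorem is proved by counting. When $G$ is not amenable there is no invariant density to count with, and we need a different argument.

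\medskip
The same obstacle appears in the theory of quasicrystals. Meyer \cite{Meyer} studied relatively dense, uniformly discrete sets $\La\subset\R^n$ such that $\La-\La\subset \La+F$ with $F$ finite. Lagarias \cite{Lagarias} proved that a relatively dense set has this property as soon as $\La-\La$ is uniformly discrete, and this has become the usual definition of a {\em Meyer set}. See \cite{BLM} for compactly generated abelian groups, and \cite{Konieczny} for a proof through additive combinatorics. Bj\"orklund and Hartnick \cite{BH} carried Meyer's original condition over to arbitrary locally compact groups, under the name of {\em uniform approximate lattices}. Machado has extended Meyer's theory, including results of Lagarias type, to amenable groups; cf. \cite{Machado}. As far as we know, Lagarias' theorem was open for nonamenable groups such as $SL(2,\R)$. We prove it in general:

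\begin{theorem}\label{thm:meyer}
Let $G$ be a second countable locally compact group and let $\La\subset G$ be relatively dense. Suppose that $\La^{-1}\La$ is uniformly discrete, or merely uniformly locally finite. Then there are a uniform approximate lattice $\Si\subset G$ and a finite set $F\subset G$ such that
$$
\La\subset \Si F \quad\hbox{and}\quad \Si\subset \La F.
$$
\end{theorem}

The proof, given in section \ref{sec:meyer}, replaces the invariant density by a random walk on $G$.

\medskip
For particular groups these theorems take a more concrete form. For instance:

1. An algebraic quasihomomorphism to a torsion-free hyperbolic group is either bi-close to a homomorphism or, on a finite index subgroup, bi-close to a quasimorphism with values in a cyclic subgroup (Theorem \ref{thm:hyp}).

2. Algebraic quasihomomorphisms from irreducible higher rank lattices to hyperbolic groups and to mapping class groups have finite image (Corollary \ref{cor:lattices}).

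3. A relatively dense set $\La\subset SL(n,\R)$ with $\La^{-1}\La$ uniformly discrete is covered by finitely many right translates of a lattice or of an arithmetic model set (Corollary \ref{cor:arith}). This uses Hrushovski's classification of approximate lattices \cite{Hrushovski}.

\medskip
Discreteness of the target is essential in Theorem \ref{main}. In \S\ref{sec:lie} we construct algebraic quasihomomorphisms from any noncompact simple Lie group with finite center to itself which are not bi-bounded perturbations of homomorphisms. This answers a question from \cite[\S 9.1]{FK} in the negative.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

For subsets $A,B$ of a group, $AB$ denotes the set of products and $A^n$ the set of products of $n$ elements of $A$. A set is {\em symmetric} if $A=A^{-1}$. A {\em $k$-approximate subgroup} is a symmetric set $\Si$ containing $1$ such that $\Si^2$ is covered by $k$ right translates of $\Si$.

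A subset $A$ of a locally compact group $G$ is {\em relatively dense} if $AC=G$ for some compact set $C$. It is {\em uniformly discrete} if $|A\cap gU|\le 1$ for some neighborhood $U$ of $1$ and all $g\in G$. It is {\em uniformly locally finite} if $\sup_{g}|A\cap gC|<\infty$ for every compact $C$; uniformly discrete sets have this property. A {\em uniform approximate lattice} is a relatively dense, uniformly discrete approximate subgroup.

\medskip
We will use the main theorem of \cite{FK} in the following form.

\begin{theorem}[{\cite[Theorem 1.2]{FK}}]\label{thm:FK}
Every quasihomomorphism to a countable discrete group has a restriction to a finite index subgroup which is close to a central quasihomomorphism.
\end{theorem}

\subsection{Almost periods}

Let $\La$ be a nonempty subset of a group $\Ga$ and let $T\subset\Ga$ be a finite set containing $1$. The set of {\em $T$-almost periods} of $\La$ is
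$$
\Si_T=\{\gamma\in\Ga: \gamma\La\subset\La T \hbox{ and } \gamma^{-1}\La\subset \La T\}.
$$
It is symmetric and contains $1$. For every $n\ge1$ and $\lambda\in\La$ we have
\begin{equation}\label{eq:periods}
(\Si_T)^n\subset \Si_{T^n}\subset \La T^n\lambda^{-1}.
\end{equation}
All our approximate subgroups will come from the following form of Ruzsa's covering argument.

\begin{lemma}\label{lem:cover}
Suppose that for all $\lambda_0,\ldots,\lambda_K\in\La$ there are $i\ne j$ with $\lambda_i\lambda_j^{-1}\in\Si_T$. Then $\La\subset\Si_TF$ for some $F\subset \La$ with $|F|\le K$, and $\Si_T$ is a $K|T|^2$-approximate subgroup.
\end{lemma}
\proof Let $F\subset \La$ be maximal with the property that $\lambda'\lambda^{-1}\notin\Si_T$ for distinct $\lambda,\lambda'\in F$. Then $|F|\le K$ and $\La\subset\Si_TF$. By \eqref{eq:periods}, $(\Si_T)^2\subset \Si_TFT^2\lambda^{-1}$. \qed

\section{Maps of small doubling}\label{sec:doubling}

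Throughout this section, $f:G\to H$ has doubling at most $K$.

\subsection{Deviations}

Set $c(x,y)=f(x)^{-1}f(xy)\in I(y)$. Then
\begin{equation}\label{eq:cocycle}
c(x,yz)=c(x,y)\,c(xy,z).
\end{equation}
We think of $y\mapsto c(x,y)$ as the map $f$ viewed from the point $x$. The {\em deviation} between the views from $x$ and from $x'$ is
$$
\delta(x,x';y)=c(x,y)^{-1}c(x',y).
$$

\begin{proposition}\label{prop:deviation}
There is a symmetric set $T\subset H$ with $1\in T$ and $|T|\le 5K^{12}$ which has the following property. For all $x_0,\ldots,x_K\in G$ there are $i<j$ such that $\delta(x_i,x_j;y)\in T$ for every $y\in G$.
\end{proposition}

The idea is to concatenate many elements $y$, each witnessing a different deviation. A definite proportion of these deviations will still be visible in the increments along the product, where there is room for only $K^2$ of them.

\proof Let $M=\binom{K+1}{2}\le K^2$ be the number of pairs $e=(i,j)$ with $0\le i<j\le K$. We look for $T$ greedily, starting with $T_0=\{1\}$. If $T_{\nu-1}$ does not have the required property, then there are $x_0^\nu,\ldots,x_K^\nu\in G$ and, for each pair $e=(i,j)$, an element $y^\nu_e\in G$ such that
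$$
\delta^\nu_e:=\delta(x_i^\nu,x_j^\nu;y_e^\nu)\notin T_{\nu-1}.
$$
Let $T_\nu$ be obtained by adding these $M$ elements and their inverses to $T_{\nu-1}$. Suppose that the process runs for $N$ steps. We will show that $N\le 2M^2K^6$. Hence it stops at a set $T$ of cardinality at most $1+4M^3K^6\le 5K^{12}$. Note that $\delta_e^\nu\ne\delta_{e'}^{\nu'}$ whenever $\nu\neq\nu'$.

Put $n=2MK^2$. For $m=1,\ldots,n$, choose an index $\nu_m\in\{1,\ldots,N\}$ and a pair $e_m=(i,j)$, all choices being uniform and independent. Write
$$
\xi_m=x_i^{\nu_m},\quad \xi_m'=x_j^{\nu_m},\quad y_m=y_{e_m}^{\nu_m},\quad \delta_m=\delta_{e_m}^{\nu_m},
$$
and
$$
g_m=y_1\cdots y_m,\quad h_m=y_{m+1}\cdots y_n,\quad g=g_n,
$$
with $g_0=h_n=1$. Define
$$
D_m=I(h_m)^{-1}\,\delta_m\, I(h_m), \qquad |D_m|\le K^2.
$$

\medskip
{\bf Successful steps.} Put $z=\xi_mg_{m-1}^{-1}$ and $z'=\xi_m'g_{m-1}^{-1}$. Call the step $m$ {\em successful} if $c(z,g_{m-1})=c(z',g_{m-1})$. Once $g_{m-1}$ and $\nu_m$ are known, two of the $K+1$ elements
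$$
c(x_i^{\nu_m}g_{m-1}^{-1},\,g_{m-1})\in I(g_{m-1}), \quad i=0,\ldots,K,
$$
coincide. Therefore each step is successful with probability at least $1/M$. By \eqref{eq:cocycle},
$$
c(z,g)=c(z,g_{m-1})\,c(\xi_m,y_m)\,c(\xi_my_m,h_m),
$$
and similarly for $z'$. Thus, at a successful step,
$$
c(z,g)^{-1}c(z',g)=c(\xi_my_m,h_m)^{-1}\,\delta_m\, c(\xi_m'y_m,h_m).
$$
In particular, $D_m$ meets the set $I(g)^{-1}I(g)$, which has at most $K^2$ elements. It follows that the number of successful steps is at most $K^2$ plus the number of pairs $m<l$ with $D_m\cap D_l\ne\emptyset$.

\medskip
{\bf Collisions.} If $m<l$ and $D_m\cap D_l\neq\emptyset$, then
$$
\delta_m\in I(h_m)\,D_l\, I(h_m)^{-1}.
$$
The set on the right has at most $K^4$ elements and depends only on the choices made after step $m$. The element $\delta_m$ is independent of these choices and takes each value with probability at most $1/N$. Hence $D_m\cap D_l\ne\emptyset$ with probability at most $K^4/N$.

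\medskip
Taking expectations, we obtain
$$
2K^2=\frac nM\le K^2+\frac{n^2}{2}\cdot\frac{K^4}{N}=K^2+\frac{2M^2K^8}{N}.
$$
Thus $N\le 2M^2K^6$. \qed

\subsection{Proof of Theorem \ref{thm:doubling}}

Let $\La\subset G\times H$ be the graph of $f$. We regard the set $T$ of Proposition \ref{prop:deviation} as a subset of $\{1\}\times H$. Since $T$ is symmetric, $(g,h)$ is a $T$-almost period of $\La$ if and only if
\begin{equation}\label{eq:graph}
hf(x)\in f(gx)T \quad\hbox{for all } x\in G.
\end{equation}
The same applies to the powers of $T$. Suppose that $\delta(x,x';y)\in T$ for all $y$. Then
$$
f(x)f(x')^{-1}\cdot f(x'y)=f(xy)\,\delta(x,x';y)\in f(xy)T,
$$
so $(x,f(x))\cdot(x',f(x'))^{-1}\in\Si_T$. Hence Lemma \ref{lem:cover} applies. Together with \eqref{eq:periods}, it proves Part 1 with $\Si=\Si_T$.

Let $A$ be the projection of $\Si$ to $G$. It is symmetric and contains $1$, and $K$ right translates of $A$ cover $G$. Therefore the subgroup $G_1$ generated by $A$ has index at most $K$, and it is itself covered by at most $K$ sets $Ar$ with $r\in G_1$. Consider the Cayley graph of $G_1$ with the edges $\{g,ag\}$, $a\in A$. Each set $Ar$ has diameter at most $2$, so it contains at most three vertices of any geodesic. Consequently, $G_1=A^{3K}$.

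For each $g\in G_1$, choose $\varphi(g)\in H$ such that $(g,\varphi(g))\in\Si^{3K}$. By \eqref{eq:periods} and \eqref{eq:graph},
$$
\varphi(g)f(x)\in f(gx)T^{3K} \quad\hbox{for all } x\in G.
$$
If $d$ is a defect of $\varphi$, then $(1,d)\in\Si^{9K}$, whence $d\in f(1)T^{9K}f(1)^{-1}$. Thus $\varphi$ is a quasihomomorphism. This proves Part 2. \qed

\begin{corollary}\label{cor:geometric}
Suppose that $H$ is countable and $f:G\to H$ has finite doubling, e.g., $f$ is a geometric quasihomomorphism. Then the restriction of $f$ to a finite index subgroup is close to a central quasihomomorphism.
\end{corollary}
\proof Taking $x=1$ in Part 2, we see that $f|G_1$ is close to $\varphi$. Now apply Theorem \ref{thm:FK} to $\varphi$. \qed

\section{Rigidity of algebraic quasihomomorphisms}\label{sec:algebraic}

An algebraic quasihomomorphism need not have finite doubling. For example, one can multiply a homomorphism on the left by an arbitrary function with finite image. In this section we show that the errors on the left can always be removed.

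\begin{proposition}\label{prop:alg}
Every algebraic quasihomomorphism $f:G\to H$ is bi-close to a geometric one.
\end{proposition}

Theorem \ref{main} follows from this proposition and Corollary \ref{cor:geometric}.

\subsection{Holonomy}

We may assume that the set $S$ in the definition is symmetric and contains $1$. For all $b,x\in G$, fix a decomposition
\begin{equation}\label{eq:uv}
f(bx)=u(b,x)\,f(b)\,v(b,x),\qquad u(b,x)\in S,\quad v(b,x)\in Sf(x)S .
\end{equation}
For each $b$, the map $v(b,\cdot)$ is bi-close to $f$. Its failure to be geometric is measured by the {\em holonomy}
$$
\tau(b,x,y)=v(b,y)^{-1}\,v(b,x)\,v(bx,x^{-1}y).
$$
Indeed,
\begin{equation}\label{eq:incr}
v(b,x)^{-1}v(b,y)\in S f(x^{-1}y)S\cdot\tau(b,x,y)^{-1}.
\end{equation}

The holonomy is constrained in two ways. First, it belongs to the finite set
$$
\Theta(x,y)=Sf(y)^{-1}S^2f(x)S^2f(x^{-1}y)S,
$$
which does not depend on $b$. Second, applying \eqref{eq:uv} twice, we get
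$$
f(by)=u(bx,x^{-1}y)\,u(b,x)\,f(b)\,v(b,x)\,v(bx,x^{-1}y).
$$
Comparing this with $f(by)=u(b,y)f(b)v(b,y)$, we find that
\begin{equation}\label{eq:conj}
\tau(b,x,y)=f(by)^{-1}\,\sigma\, f(by),
\end{equation}
where $\sigma=u(b,y)\,u(b,x)^{-1}u(bx,x^{-1}y)^{-1}\in S^3$.

\begin{lemma}\label{lem:holonomy}
There is a finite set $T\subset H$ such that for every finite $E\subset G$ there exists $b\in G$ with $\tau(b,x,y)\in T$ for all $x,y\in E$.
\end{lemma}
\proof Suppose not. Then for each finite $T\subset H$ there is a finite set $E(T)\subset G$ such that every $b\in G$ admits $x,y\in E(T)$ with $\tau(b,x,y)\notin T$. Put $n=|S|^4+1$.

We first define finite sets $E_j\subset G$ and $W_j,T_j,\Theta_j\subset H$ by descending induction on $j=n,\ldots,1$:
\begin{align*}
W_j&=\bigcup_{y_{j+1}\in E_{j+1},\ldots,\,y_n\in E_n} Sf(y_{j+1}\cdots y_n)S, \\
T_j&=\bigcup_{i>j}W_jW_i^{-1}\Theta_iW_iW_j^{-1},\\
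E_j&=E(T_j), \qquad \Theta_j=\bigcup_{x,y\in E_j}\Theta(x,y).
\end{align*}
Here $W_n=Sf(1)S$ and $T_n=\emptyset$.

Next, we choose points in the ascending order. Put $b_0=1$. Given $b_{j-1}$, pick $x_j,y_j\in E_j$ such that
$$
\tau_j:=\tau(b_{j-1},x_j,y_j)\notin T_j,
$$
and put $b_j=b_{j-1}y_j$. Then $\tau_j\in\Theta_j$. By \eqref{eq:conj} and \eqref{eq:uv},
$$
\tau_j=f(b_j)^{-1}\sigma_jf(b_j),\qquad f(b_n)=s_jf(b_j)w_j,
$$
for some $\sigma_j\in S^3$, $s_j\in S$ and $w_j\in W_j$. Therefore
$$
w_j^{-1}\tau_jw_j=f(b_n)^{-1}\,s_j\sigma_js_j^{-1}\,f(b_n).
$$
There are at most $|S|^4<n$ possible pairs $(s_j,\sigma_j)$, so the right-hand side is the same for two indices $j<i$. But then
$$
\tau_j=w_jw_i^{-1}\tau_iw_iw_j^{-1}\in T_j,
$$
a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:alg}}

Let $T$ be given by Lemma \ref{lem:holonomy}. In the compact space $\prod_{x\in G}Sf(x)S$, consider the closed conditions
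$$
f'(x)^{-1}f'(y)\in Sf(x^{-1}y)ST^{-1}, \qquad x,y\in G,
$$
on a map $f':G\to H$. By the lemma and \eqref{eq:incr}, any finitely many of them are satisfied by $f'=v(b,\cdot)$ for a suitable $b$. Hence some $f'$ satisfies all of them. This map is bi-close to $f$, and
$$
f'(xy)\in f'(x)\,Sf(y)ST^{-1}\subset f'(x)\,S^2\,f'(y)\,S^2T^{-1}
$$
for all $x,y\in G$. Thus $f'$ is geometric. \qed

\section{Meyer sets in locally compact groups}\label{sec:meyer}

In this section we prove Theorem \ref{thm:meyer}. Put $P=\La^{-1}\La$. Fix a compact symmetric neighborhood $B$ of $1$ and an integer $K$ such that
$$
\La B=G, \qquad |P\cap gB|\le K \quad\hbox{for all } g\in G .
$$
The set $P$ is symmetric, and it meets each compact set in finitely many points. In particular, $P$ and $\La$ are countable.

The proof of Proposition \ref{prop:deviation} does not apply here. There, the fibers of $G\times H\to G$ were at the same time left and right cosets, whereas the sets $gB$ and $Bg$ can be very different. We will pass between these two families by means of a random walk.

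\subsection{Copies of $\La$}

A {\em copy} is a left translate of $\La$. Every copy $Y$ meets every set $gB$ and satisfies $Y^{-1}Y=P$. The copies {\em through $1$}, i.e., those containing $1$, are the sets $\lambda^{-1}\La$, $\lambda\in\La$. They are contained in $P$. Hence:

\medskip
(a) Among any $K+1$ copies through $1$, two have a common point in any given set $gB$.

\medskip
In \S\S 5.1--5.4, the letter $T$, with or without a subscript, denotes a finite symmetric subset of $G$ containing $1$. Two copies $Y,Y'$ are {\em $T$-linked at $g\in G$} if there are $y\in Y\cap gB$ and $y'\in Y'\cap gB$ with $y^{-1}y'\in T$. This relation has the following two properties.

\medskip
(b) Let $P_0=P\cap B^2$. If two copies are joined by a chain of at most three $T$-links at $g$, then they are $TP_0TP_0T$-linked at $g$. Indeed, two points of $Y\cap gB$ differ by an element of $P_0$.

\medskip
(c) For every $T$ and every compact $C\subset G$, there is $T_1\supset T$ such that copies which are $T$-linked at $g$ are $T_1$-linked at each $g'\in gC$. Indeed, if $y\in Y\cap gB$ and $y_1\in Y\cap g'B$, then $y^{-1}y_1$ lies in the finite set $Q=P\cap BCB$. So we can take $T_1=T\cup Q^{-1}TQ$.

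\subsection{A random walk}

Fix a left Haar measure $m$ on $G$. Let $C_1\subset C_2\subset\ldots$ be compact symmetric sets whose interiors cover $G$. Choose finite sets $F_k$ with $BC_k\subset F_kB$, and then positive integers $n_k$ with $\sum_k|F_k|e^{-n_k}\le 1/2$. Define
$$
\ell(g)=\min\{n_{k_1}+\ldots+n_{k_r}: r\ge0,\ g\in C_{k_1}\cdots C_{k_r}\}.
$$
The function $\ell$ is Borel, subadditive, symmetric and bounded on compact sets. Since $C_{k_1}\cdots C_{k_r}\subset F_{k_1}\cdots F_{k_r}B$, we have $\int e^{-\ell}dm\le 2m(B)$. Let $p$ be the probability density proportional to $e^{-\ell}$.

Let $w_n$ be the product of $n$ independent random elements with density $p$, so that $w_{n+1}$ is obtained from $w_n$ by multiplication on the right. For $n\ge 1$ the density of $w_n$ is the convolution power $p_n=p^{*n}$. We have
\begin{equation}\label{eq:harnack}
p_n(g^{-1})=p_n(g),\qquad e^{-\ell(b)}p_n(g)\le p_n(gb)\le e^{\ell(b)}p_n(g)
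\end{equation}
for all $g,b\in G$. The inequalities hold for $p$, and hence for $p_n=p_{n-1}*p$. The equality follows by induction from the identity $(\alpha*\beta)^\vee=\beta^\vee*\alpha^\vee$, where $\alpha^\vee(g)=\alpha(g^{-1})$. This identity uses only the left invariance of $m$.

Put $L=\sup_Be^{\ell}$ and $\kappa=1/(KL^2)$. The next lemma is the passage between left and right.

\begin{lemma}\label{lem:flip}
Suppose that $A\subset P$ and $BA=G$. Then $\Prob(w_n\in AB)\ge\kappa$ for all $n\ge1$.
\end{lemma}
\proof Since $A^{-1}B=G$, \eqref{eq:harnack} gives
$$
1\le\sum_{a\in A}\Prob(w_n\in a^{-1}B)\le L\,m(B)\sum_{a\in A}p_n(a).
$$
Each point of $G$ lies in at most $K$ of the sets $aB$, $a\in A$. Therefore
$$
\Prob(w_n\in AB)\ge\frac1K\sum_{a\in A}\Prob(w_n\in aB)\ge\frac{m(B)}{KL}\sum_{a\in A}p_n(a)\ge\kappa. \qed
$$

\medskip
We also fix a Banach limit $\LIM$, that is, a positive, normalized, shift-invariant linear functional on bounded real sequences.

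\subsection{Copies rarely separate}

Given $T$, let $\mathcal S_{n,k}$ be the following event: there are two copies through $1$ which have a common point in $w_jB$ for some $j\in[n,n+k]$, but are not $T$-linked at $w_{n+k}$. There are only countably many copies through $1$, so this event and the functions below are measurable.

\begin{lemma}\label{lem:rare}
There exists $T$ such that
$$
\LIM_n\ \Prob(\mathcal S_{n,k})\le\kappa/10 \quad\hbox{for every } k\ge 1.
$$
\end{lemma}

It is important that $T$ does not depend on $k$.

\proof Let $\rho_T(g)$ be the largest number of copies through $1$, no two of which are $T$-linked at $g$. By (a), $\rho_T\le K$. Put
$$
r(T)=\LIM_n\ \Exp\,\rho_T(w_n),
$$
and choose $T$ such that $r(T)\le r(T_2)+\kappa/10$ for every $T_2$.

Fix $k$ and $\eta>0$. There is a compact set $C$ such that, for all $n$, the event
$$
\mathcal R_n=\{w_i^{-1}w_j\in C \hbox{ for all } i,j\in[n,n+k]\}
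$$
has probability at least $1-\eta$. Let $T_1$ be given by (c), and put $T_2=T_1P_0T_1P_0T_1$.

Suppose that $\mathcal R_n$ occurs. Let $Y_1,\ldots,Y_\rho$, where $\rho=\rho_{T_2}(w_n)$, be copies through $1$, no two of which are $T_2$-linked at $w_n$. By (c), no two of them are $T$-linked at $w_{n+k}$. Hence $\rho_T(w_{n+k})\ge\rho$.

Suppose that $\mathcal S_{n,k}$ occurs as well, and let $Y,Y'$ be copies witnessing it. They are $T$-linked at $w_j$, hence $T_1$-linked at $w_n$. By (b), at most one of the $Y_i$ is $T_1$-linked at $w_n$ to $Y$ or to $Y'$. Discard this $Y_i$, if it exists, and add $Y$ and $Y'$ to the family. We obtain at least $\rho+1$ copies. By (c) and the choice of $Y,Y'$, no two of them are $T$-linked at $w_{n+k}$.

Thus, in all cases,
$$
\rho_T(w_{n+k})\ge\rho_{T_2}(w_n)+{\bf 1}_{\mathcal S_{n,k}}-(K+1)(1-{\bf 1}_{\mathcal R_n}).
$$
Take expectations and apply $\LIM_n$. By shift invariance,
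$$
\LIM_n\ \Prob(\mathcal S_{n,k})\le r(T)-r(T_2)+(K+1)\eta\le\kappa/10+(K+1)\eta.
$$
Since $\eta$ is arbitrary, the lemma follows. \qed

\subsection{Parallel copies}

From now on, $T$ is the set given by Lemma \ref{lem:rare}. For copies $Y,Y'$ and $x\in G$, put
$$
q_k(Y,Y';x)=\Prob(Y \hbox{ and } Y' \hbox{ are $T$-linked at } xw_k).
$$
We say that $Y,Y'$ are {\em parallel} if $\LIM_k q_k(Y,Y';x)\ge1/2$ for {\em every} $x\in G$.

\begin{lemma}\label{lem:parallel}
Among any $K+1$ copies $Y_0,\ldots,Y_K$ through $1$, two are parallel.
\end{lemma}
\proof Suppose not. Then for each pair $e=(i,j)$ with $i<j$ there is $x_e\in G$ such that the sequence $q_k(e):=q_k(Y_i,Y_j;x_e)$ satisfies
\begin{equation}\label{eq:half}
\LIM_k\ q_k(e)<1/2 .
\end{equation}
The points $x_e$ may be very far from $1$. We will show that the walk nevertheless finds one of these configurations if it is given enough time.

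\medskip
{\bf Step 1: Good positions.} Let
$$
A=\bigcup_{i<j}(Y_i\cap Y_j)^{-1}\subset P.
$$
By (a), $A^{-1}B=G$, that is, $BA=G$. Call $g\in G$ {\em good} if $g\in AB$. By Lemma \ref{lem:flip}, $w_n$ is good with probability at least $\kappa$, for every $n\ge1$.

For good $g$ choose, in a Borel way, an element $a=a(g)\in A\cap gB$ and a pair $e(g)=(i,j)$ with $a^{-1}\in Y_i\cap Y_j$. Then both copies $aY_i$ and $aY_j$ contain $1$ and the point $a\in gB$. Put
$$
\psi(g)=a(g)\,x_{e(g)}.
$$
These two copies are $T$-linked at $\psi(g)w_k$ with probability $q_k(e(g))$.

\medskip
{\bf Step 2: Restarting the walk.} The elements $g^{-1}\psi(g)$ lie in the compact set $\bigcup_eBx_e$. Since $\ell$ is subadditive, there is $\epsilon\in(0,1)$ such that
$$
p(g^{-1}u)\ge\epsilon\, p(\psi(g)^{-1}u)
$$
for all good $g$ and all $u\in G$. We can therefore realize the random walk by the splitting construction of Nummelin \cite{Nummelin}. Whenever $w_j=g$ is good, toss a coin which shows heads with probability $\epsilon$. On heads, draw $w_{j+1}$ with the density $u\mapsto p(\psi(g)^{-1}u)$. On tails, draw it with the density
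$$
u\mapsto \frac{p(g^{-1}u)-\epsilon\, p(\psi(g)^{-1}u)}{1-\epsilon}.
$$
The law of the sequence $(w_n)$ is unchanged. Conditioned on the past and on heads at time $j$, the position $w_{j+k}$, $k\ge1$, is distributed as the position after $k$ steps of a new walk started at $\psi(w_j)$.

Choose an integer $l$ with $(1-\epsilon)^{\kappa l/2}\le\kappa/4$. Given $n\ge1$, let $t$ be the first time $\ge n$ at which a coin shows heads. The number of $j\in[n,n+l)$ such that $w_j$ is good is at most $l$, and its expectation is at least $\kappa l$. So it is at least $\kappa l/2$ with probability at least $\kappa/2$. The probability that $\lceil\kappa l/2\rceil$ coins are tossed from time $n$ on, and that the first $\lceil\kappa l/2\rceil$ of them all show tails, is at most $\kappa/4$. Hence
\begin{equation}\label{eq:restart}
\Prob(t<n+l)\ge\kappa/4.
\end{equation}

\medskip
{\bf Step 3: Separation.} For $0\le s<l$ and a pair $e$, let $\alpha_n(s,e)$ be the probability that $t=n+s$ and $e(w_t)=e$. Let $k>l$. Conditioned on this event, the two copies associated with $w_t$ in Step 1 fail to be $T$-linked at $w_{n+k}$ with probability $1-q_{k-s}(e)$. When they fail to be linked, $\mathcal S_{n,k}$ occurs. Thus
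$$
\Prob(\mathcal S_{n,k})\ge\sum_{s,e}\alpha_n(s,e)\,\bigl(1-q_{k-s}(e)\bigr).
$$
The sum is finite. Apply first $\LIM_n$ and then $\LIM_k$. By Lemma \ref{lem:rare}, \eqref{eq:half} and \eqref{eq:restart}, we obtain
$$
\frac{\kappa}{10}\ge\frac12\sum_{s,e}\LIM_n\ \alpha_n(s,e)\ge\frac\kappa8,
$$
a contradiction. \qed

\medskip
Being parallel is a condition on the behavior of two copies at infinity. We now convert it into a statement about each of their points.

\begin{lemma}\label{lem:uniform}
There is a finite set $T^*\subset G$ such that $Y\subset Y'(T^*)^{-1}$ for all parallel copies $Y,Y'$.
\end{lemma}
\proof For $w\in G$, define
$$
D(w)=B\cap\bigl((P\cap wB)\,T\,P\bigr).
$$
Since $|B\cap gP|\le K$ for every $g\in G$, we have $|D(w)|\le K^2|T|$. Therefore the set
$$
T^*=\{d\in B: \LIM_k\ \Prob(d\in D(w_k))\ge1/2\}
$$
has at most $2K^2|T|$ elements.

Let $Y,Y'$ be parallel and let $y\in Y$. Choose $d\in B$ with $yd\in Y'$. Suppose that $Y$ and $Y'$ are $T$-linked at $yw$. Then there are $y_1\in Y\cap ywB$ and $t\in T$ with $y_1t\in Y'$, and
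$$
d=(y^{-1}y_1)\cdot t\cdot\bigl((y_1t)^{-1}yd\bigr)\in(P\cap wB)\,T\,P.
$$
Hence $\Prob(d\in D(w_k))\ge q_k(Y,Y';y)$ for all $k$. It follows that $d\in T^*$, so $y\in Y'(T^*)^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm:meyer}}

Put $U=\{1\}\cup(T^*)^{-1}$, and let $\Si=\Si_U$ be the set of $U$-almost periods of $\La$. Let $\lambda_0,\ldots,\lambda_K\in\La$. By Lemma \ref{lem:parallel}, two of the copies $\lambda_i^{-1}\La$ are parallel, say those with the indices $i\neq j$. Being parallel is a symmetric relation, so Lemma \ref{lem:uniform} gives
$$
\lambda_i^{-1}\La\subset\lambda_j^{-1}\La U \quad\hbox{and}\quad \lambda_j^{-1}\La\subset\lambda_i^{-1}\La U.
$$
In other words, $\lambda_i\lambda_j^{-1}\in\Si$. By Lemma \ref{lem:cover}, $\Si$ is an approximate subgroup, and finitely many of its right translates cover $\La$. In particular, $\Si$ is relatively dense.

By \eqref{eq:periods}, the set $\Si^2\supset\Si$ is covered by finitely many right translates of $\La$. Hence $\Si^{-1}\Si=\Si^2$ meets each compact set in finitely many points, and $\Si$ is uniformly discrete. Thus $\Si$ is a uniform approximate lattice with the required properties. \qed

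\medskip
Recall that a {\em model set} in $G$ is obtained from a lattice $\Ga<G\times G'$, where $G'$ is locally compact, by projecting to $G$ those elements of $\Ga$ whose second coordinate lies in a fixed compact neighborhood of $1$. We call it {\em arithmetic} if $\Ga$ is an arithmetic or $S$-arithmetic lattice. Hrushovski \cite{Hrushovski} proved that every approximate lattice in $SL(n,\R)$ is commensurable with a lattice or with an arithmetic model set. Here two approximate subgroups are {\em commensurable} if each is covered by finitely many translates of the other. Combining this with Theorem \ref{thm:meyer}, we obtain:

\begin{corollary}\label{cor:arith}
Let $\La\subset SL(n,\R)$ be a relatively dense set such that $\La^{-1}\La$ is uniformly discrete. Then $\La$ is covered by finitely many right translates of a lattice or of an arithmetic model set.
\end{corollary}

\section{Hyperbolic groups and mapping class groups as targets}\label{sec:targets}

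For hyperbolic targets, the passage to a finite index subgroup in Theorem \ref{main} is needed only in the elementary case.

\begin{theorem}\label{thm:hyp}
Let $H$ be a torsion-free hyperbolic group and let $f:G\to H$ be an algebraic quasihomomorphism. Then one of the following holds:

1. The map $f$ is bi-close to a homomorphism $G\to H$.

2. The restriction of $f$ to a finite index subgroup is bi-close to a quasimorphism with values in a cyclic subgroup of $H$.

\noindent If $f$ is geometric, then ``bi-close'' can be replaced by ``close''.
\end{theorem}
\proof Let $\varphi:G_o\to H$ be given by Theorem \ref{main}. We may assume that $G_o$ is normal in $G$. Centralizers of nontrivial elements of $H$ are cyclic. So either $\varphi$ takes values in a cyclic subgroup, and we are in the second case, or $\varphi$ is a homomorphism with nonelementary image. Assume the latter. Then the image of each finite index subgroup of $G_o$ has trivial centralizer in $H$.

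Fix $r\in G$. Since $f$ is algebraic, the maps $g\mapsto f(rgr^{-1})$ and $f$ are bi-close. Hence so are the homomorphisms $\varphi_r(g)=\varphi(rgr^{-1})$ and $\varphi$. This means that $G_o$ is covered by finitely many sets of the form
$$
\{g\in G_o:\varphi_r(g)=s\varphi(g)s'\}, \quad s,s'\in H.
$$
Such a set is either empty or a coset of the subgroup
$$
\{g\in G_o:\varphi_r(g)=s\varphi(g)s^{-1}\}.
$$
By B.~H.~Neumann's lemma \cite{Neumann}, if finitely many cosets cover a group, then one of the corresponding subgroups has finite index. Thus there is $\chi(r)\in H$ such that
$$
\varphi(rgr^{-1})=\chi(r)\varphi(g)\chi(r)^{-1}
$$
for all $g$ in a finite index subgroup of $G_o$. By triviality of centralizers, $\chi(r)$ is unique. Uniqueness implies that $\chi:G\to H$ is a homomorphism extending $\varphi$.

Finally, let $r$ range over a finite set of coset representatives of $G_o$. For $g\in G_o$ we have
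$$
f(gr)\in Sf(g)Sf(r)S,\qquad \chi(gr)=\varphi(g)\chi(r).
$$
Hence $f$ is bi-close to $\chi$. If $f$ is geometric, then the leftmost factor $S$ is absent and $f|G_o$ is close to $\varphi$, so $f$ is close to $\chi$. \qed

\begin{corollary}\label{cor:lattices}
Let $\Ga$ be an irreducible lattice in a connected semisimple Lie group of real rank $\ge2$, with finite center and no compact factors. Let $H$ be a hyperbolic group or the mapping class group of a surface of finite type. Then every algebraic quasihomomorphism $f:\Ga\to H$ has finite image.
\end{corollary}
\proof By \cite[Corollaries 4.3 and 7.2]{FK}, every quasihomomorphism from such a lattice to $H$ has finite image. A finite index subgroup of $\Ga$ is again such a lattice. Hence, by Theorem \ref{main}, $f$ has finite image on some finite index subgroup $\Ga_o$. The relation $f(gr)\in Sf(g)Sf(r)S$ shows that it has finite image on each coset of $\Ga_o$. \qed

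\section{Limits of the rigidity}\label{sec:limits}

\subsection{The Brooks construction}\label{sec:brooks}

In \cite[\S 9.2]{FK}, a map $f_{u,v}:F_2\to F_2$ is defined by listing, in their order of appearance, the occurrences of $u^{\pm1}$ and $v^{\pm1}$ in a reduced word. It is asserted there that $f_{u,v}(xy)\in f_{u,v}(x)Sf_{u,v}(y)$ for a finite set $S$. This is incompatible with \cite{Moravec} and with Theorem \ref{thm:hyp}, so we point out the gap. In the notation of \cite{FK},
$$
f_{u,v}(x)=X_1Y_1Z_1,\quad f_{u,v}(y)=Z_1^{-1}Y_2Z_2,\quad f_{u,v}(xy)=X_1Y_3Z_2,
$$
where the words $Y_i$ have bounded length. The middle error term is therefore
$$
Z_1^{-1}\,(Y_1^{-1}Y_3Y_2^{-1})\,Z_1,
$$
and the conjugation by the unbounded word $Z_1$ was omitted. This does not affect any result of \cite{FK} that we have used.

The computation does show that the defects of $f_{u,v}$ are conjugates of finitely many elements. Hence the composition of $f_{u,v}$ with any quasimorphism is a quasimorphism, that is, $f_{u,v}$ is a quasimorphism in the sense of Hartnick and Schweitzer \cite{HS}. Among the generalizations of homomorphisms compared in \cite[\S 9]{FK}, theirs is thus the only one which admits exotic examples with discrete targets.

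\subsection{Lie groups}\label{sec:lie}

For a Lie group target, algebraic quasihomomorphisms and bi-closeness are defined with compact sets in place of finite ones. It is asked in \cite[\S 9.1]{FK} whether every algebraic quasihomomorphism from a simple Lie group of rank $\ge2$ to itself is bi-close to a homomorphism.

Let $G$ be a connected noncompact simple Lie group with finite center. Let $G=\mathcal K\exp(\mathfrak a^+)\mathcal K$ be a Cartan decomposition and let $\mu:G\to\mathfrak a^+$ be the Cartan projection.

\begin{proposition}
For every $t>0$, the map $f_t(x)=\exp(t\mu(x))$ is an algebraic quasihomomorphism $G\to G$. If $t$ is irrational, then $f_t$ is not bi-close to any homomorphism.
\end{proposition}
\proof By a theorem of Kapovich, Leeb and Millson \cite{KLM}, the set of triples $(\mu(x),\mu(y),\mu(xy))$, where $x,y\in G$, is a convex cone. Hence, given $x$ and $y$, there are $x',y'\in G$ with
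$$
\mu(x')=t\mu(x),\quad \mu(y')=t\mu(y),\quad \mu(x'y')=t\mu(xy).
$$
Therefore
$$
f_t(xy)\in \mathcal Kx'y'\mathcal K\subset \mathcal K f_t(x)\mathcal K f_t(y)\mathcal K.
$$

For the operator norm defined by the Cartan involution, $\|\Ad f_t(x)\|=\|\Ad x\|^t$. Let $u\in G$ be such that $\Ad u$ is unipotent and nontrivial. Then $\|\Ad u^k\|\asymp k^d$ for an integer $d\ge1$. If a homomorphism $\chi$ is bi-close to $f_t$, then $\|(\Ad\chi(u))^k\|\asymp k^{td}$. By the Jordan normal form, $td$ is an integer. \qed

\medskip
Finally, approximate lattices can also be defined without cocompactness, see \cite{BH, Hrushovski}. Our proof of Theorem \ref{thm:meyer} uses cocompactness throughout, which leaves the following open.

\begin{question}
Suppose that $\La^{-1}\La$ is uniformly discrete and that $\La C=G$ for a Borel set $C$ of finite Haar measure. Is $\La$ covered by finitely many right translates of a uniformly discrete approximate subgroup?
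\end{question}

\end{document}
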